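\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}

\title[Thermalization and scattering for large solutions]
{Thermalization and scattering for large solutions of the Boltzmann equation: Very soft potential with cut-off}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the large time behavior of a gas of finite mass in $\R^N$ under the cut-off Boltzmann equation with $\gamma=1-N$. At this exponent dispersion ceases to switch off the collisions. We prove that every DiPerna--Lions solution, of any size, approaches in $L^1$ a freely moving profile which is Gaussian in $x$ for each $v$, and that the mass and the center of these Gaussians converge strongly. If the solution stays bounded in $L^p_{x,v}$ for some $p>3$, their width converges as well, so the solution scatters to a single local Maxwellian. For $-N<\gamma<1-N$ the same holds under a decay condition on the entropy production. The proof combines the compactness of the gain term with a scaling argument, and uses neither linearization nor regularity of the solution.
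\end{abstract}

\maketitle

\section{Introduction and Results}

Since the work of Illner and Shinbrot~\cite{IS84}, the Boltzmann equation for a gas in the vacuum has mostly been studied as a perturbation of free transport. Toscani~\cite{Tos87} and Bardos, Gamba, Golse and Levermore~\cite{BGGL16} showed that in this regime the H-theorem does not drive the gas to a Maxwellian. He and Jiang~\cite{HJ17} brought Strichartz estimates to the scattering problem for small data in $L^N_{x,v}$ at $\gamma=2-N$, and asked for a wider range of soft potentials. See also~\cite{AG09,HL23}.

This approach stops at $\gamma=1-N$, because the collision frequency of a dispersing gas has the size $t^{-N-\gamma}$. For $\gamma\le 1-N$ one expects instead that the gas reaches a local equilibrium along each ray $x/t=\mathrm{const}$. Chaturvedi and Luk~\cite{CL26} found this behavior for the linearized Landau equation. Li established it in dimension three for the nonlinear Landau equation~\cite{Li26a} and for the cut-off Boltzmann equation~\cite{Li26b}, under the name of leafwise thermalization. His inhomogeneous results concern regular data which are near vacuum or are well prepared at a large time. For general large data we only know of dispersion estimates such as those in~\cite{Dol99}. Here we prove thermalization for arbitrary large data at $\gamma=1-N$.

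We first fix the notation. For $N\ge2$ consider
\begin{equation}\label{E:Cauchy}
\partial_t f+v\cdot\nabla_x f=Q(f,f),\qquad f(0,x,v)=f_0(x,v)\ge0
\end{equation}
in $(0,\infty)\times\R^N\times\R^N$, where
\[
Q(f,f)=Q^+(f,f)-Q^-(f,f)=\int_{\R^N}\int_{S^{N-1}}B\,(f'f'_*-ff_*)\,d\omega\,dv_*
\]
and $v'=v-[\omega\cdot(v-v_*)]\omega$, $v_*'=v_*+[\omega\cdot(v-v_*)]\omega$. The kernel is
\begin{equation}\label{D:kernel}
B=|v-v_*|^{\gamma}\,b\Big(\frac{|(v-v_*)\cdot\omega|}{|v-v_*|}\Big),\qquad -N<\gamma\le 1-N .
\end{equation}
We assume that $b$ is positive almost everywhere and integrable over $S^{N-1}$. Put
\[
\kappa=1-N-\gamma\in[0,1).
\]
The only assumption on the initial data is
\begin{equation}\label{D:data}
\iint f_0\,\big(1+|x|^2+|v|^2+|\log f_0|\big)\,dx\,dv<\infty .
\end{equation}
By a \emph{DiPerna--Lions solution} we mean any global solution produced by the construction of~\cite{DL89,DL91}. We use only the properties listed in Proposition~\ref{P:DL}. One of them is that the entropy production
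\[
\cD(t)=\int D(f(t,x,\cdot))\,dx,\qquad
D(h)=\frac14\iiint B\,(h'h'_*-hh_*)\log\frac{h'h'_*}{hh_*}\,d\omega\,dv_*\,dv,
\]
is integrable on $(0,\infty)$.

Let $U(t)h(x,v)=h(x-tv,v)$. As in~\cite{HJ17}, we say that $f$ \emph{scatters} in $L^q_{x,v}$ to $f_+$ if $\|f(t)-U(t)f_+\|_{L^q_{x,v}}\to0$ as $t\to\infty$. For $\rho\ge0$, $a\in\R^N$ and $\theta>0$ we write
\[
M[\rho,a,\theta](z)=\rho\,(2\pi\theta)^{-N/2}e^{-|z-a|^2/(2\theta)} .
\]

Our main result is the following.

\begin{thm}\label{T:1}
Let $f$ be a DiPerna--Lions solution of~\eqref{E:Cauchy}--\eqref{D:data}. Suppose that $\gamma=1-N$, or more generally that
\begin{equation}\label{H}
t^{\kappa}\int_t^{2t}\cD(s)\,ds\longrightarrow0\qquad(t\to\infty).
\end{equation}
Then there are measurable functions $\rho_+(v)\ge0$ and $a_+(v)\in\R^N$ such that
\begin{equation}\label{E:moments}
\int f(t,x,v)\,dx\to\rho_+,\qquad \int (x-tv)f(t,x,v)\,dx\to\rho_+a_+
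\end{equation}
strongly in $L^1_v$. Moreover, there are measurable functions $\theta(t,\cdot)>0$ such that
\begin{equation}\label{E:thermal}
\big\|f(t,x,v)-M[\rho_+(v),a_+(v),\theta(t,v)](x-tv)\big\|_{L^1_{x,v}}\longrightarrow0 .
\end{equation}
\end{thm}

We make four comments on this theorem.

1. At $\gamma=1-N$, which is $\gamma=-2$ in dimension three, condition~\eqref{H} follows from the integrability of $\cD$. So nothing is assumed beyond~\eqref{D:data}. The solution need not be smooth or unique, and need not conserve energy.

2. The Gaussians in~\eqref{E:thermal} describe the \emph{spatial} shape of the group of particles with velocity $v$. On the torus, the compactness method of Desvillettes~\cite{Des90} and Lions~\cite{Lio94} gives limits along sequences of times, and these limits have finitely many parameters. Here the parameters are functions of $v$, and the limits hold as $t\to\infty$ without extracting a subsequence.

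3. The difficulty is that the gas could oscillate in $x/t$ on finer and finer scales. Velocity averaging gives no compactness in this variable, since the transport in $x/t$ acts only for a finite effective time. We show that the profile $U(-t)f(t)$ hardly changes between the times $t$ and $\Lambda t$. Being close to a Maxwellian at two different times then forces it to be equicontinuous in $v$ on the scale $1/t$. The resulting modulus of continuity is invariant under dilations, and therefore vanishes. The oscillations on scales much larger than $1/t$ are frozen by the conservation laws.

4. In the perturbative theory the wave operator is defined on a whole ball of scattering states~\cite{HJ17,BGGL16}. This fails in the entire range~\eqref{D:kernel}, with or without~\eqref{H}.

\begin{cor}\label{C:1}
If a DiPerna--Lions solution of~\eqref{E:Cauchy}--\eqref{D:data} scatters in $L^1_{x,v}$ to $f_+$, then for almost every $v$ the function $f_+(\cdot,v)$ has the form $M[\rho,a,\theta]$.
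\end{cor}

The second theorem shows that a bound on the size of the solution makes the width $\theta$ converge.

\begin{thm}\label{T:2}
In the setting of Theorem~\ref{T:1}, suppose that $\sup_{t\ge0}\|f(t)\|_{L^p_{x,v}}<\infty$ for some $p>3$. Then there is a measurable function $\theta_+(v)>0$ such that $f$ scatters to
\[
f_+(x,v)=M[\rho_+(v),a_+(v),\theta_+(v)](x)
\]
in $L^q_{x,v}$ for every $1\le q<p$. Any $p>1$ is sufficient if $f$ satisfies the local entropy inequality
\begin{equation}\label{E:local-entropy}
\partial_t\int f\log f\,dv+\nabla_x\cdot\int vf\log f\,dv\le0
\end{equation}
in the sense of distributions.
\end{thm}

Two comments follow.

1. For $N=2,3$ and $p>3$ the convergence holds in particular in the space $L^N_{x,v}$ of~\cite{HJ17}. The theorem is conditional in the same spirit as the theorem of Desvillettes and Villani~\cite{DV05} in bounded domains. It gives no rate, but it needs no derivatives, no higher moments and no lower bound.

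2. Our results fall short of an unconditional scattering theorem in two respects. We do not prove that $\theta(t,v)$ converges for every DiPerna--Lions solution. The obstacle is that the available bounds allow energy and entropy to be stored in a vanishing amount of mass. For $\gamma<1-N$ we also do not know whether~\eqref{H} can be removed.

\section{Proof of the Theorems}

We begin with the two known results that we need. The letter $C$ denotes constants which may depend on the solution but not on time.

\begin{prop}[\cite{DL89,DL91}]\label{P:DL}
Under~\eqref{D:kernel} and~\eqref{D:data} there are global solutions $0\le f\in C([0,\infty);L^1_{x,v})$ of~\eqref{E:Cauchy} with the following properties.
\begin{enumerate}
\item[(i)] For almost every $(z,v)$ the function $t\mapsto f(t,z+tv,v)$ is locally absolutely continuous, with derivative $Q(f,f)(t,z+tv,v)$.
\item[(ii)] We have $\int_0^\infty\cD\,dt<\infty$ and
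\[
\sup_{t\ge0}\iint f\,\big(1+|v|^2+|x-tv|^2+|\log f|\big)\,dx\,dv<\infty .
\]
\item[(iii)] Let $\psi(z)$ be $1$ or a component of $z$, and let $\phi$ be smooth and bounded with bounded gradient. Then for $1\le t\le t'$,
\[
\bigg|\Big[\iint\phi\Big(\frac xs\Big)\psi(x-sv)f(s,x,v)\,dx\,dv\Big]_{s=t}^{s=t'}\bigg|\le\frac Ct\,\|\nabla\phi\|_\infty .
\]
\end{enumerate}
\end{prop}

Property (iii) is not stated in this form in the references, so we verify it. The solution is the weak $L^1$ limit, at every time, of smooth solutions $f_n$ of truncated equations. These have the usual collision invariants and satisfy (ii) uniformly. The function $\psi(x-sv)$ is a collision invariant and is constant along free flow. Hence
\[
\frac d{ds}\iint\phi\Big(\frac xs\Big)\psi f_n=-\frac1{s^2}\iint\nabla\phi\Big(\frac xs\Big)\cdot(x-sv)\,\psi f_n .
\]
The right side is bounded by $Cs^{-2}\|\nabla\phi\|_\infty$. Integrate in $s$ and let $n\to\infty$, which is allowed by the bound on the second moments.

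\begin{prop}[\cite{Lio94}]\label{P:Lions}
Let $B_0=\Phi_0(|v-v_*|)\,b_0\big(|(v-v_*)\cdot\omega|/|v-v_*|\big)$ with $\Phi_0\in C_c^\infty(0,\infty)$ and $b_0\in C_c^\infty(0,1)$. Its gain operator satisfies
\[
\|Q_0^+(h,h)\|_{H^{(N-1)/2}}\le C\|h\|_{L^1}\|h\|_{L^2}.
\]
\end{prop}

For $t\ge1$ we use the profile $F$ and the pseudo-conformal transform $g$ of the solution,
\[
F(t,z,v)=f(t,z+tv,v),\qquad g(t,y,z)=f\Big(t,ty,y-\frac zt\Big)=F\Big(t,z,y-\frac zt\Big).
\]
These variables are classical, and $g(t,y,\cdot)$ is what is called a leaf in~\cite{Li26a,Li26b}. Both changes of variables preserve the Lebesgue measure. At fixed $(t,x)$ the map $v\mapsto z=x-tv$ is a similarity of ratio $t$, and it commutes with the collision rule. Therefore
\begin{equation}\label{E:scaling}
Q(f,f)\Big(t,ty,y-\frac zt\Big)=t^{\kappa-1}Q(g,g)(t,y,z),\qquad
\cD(t)=t^{\kappa-1}\int D(g(t,y,\cdot))\,dy,
\end{equation}
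where $Q$ and $D$ act on $g$ in the variable $z$. By Proposition~\ref{P:DL}(ii),
\begin{equation}\label{E:bounds}
\sup_{t\ge1}\iint g\,\big(1+|y|^2+|z|^2+|\log g|\big)\,dy\,dz<\infty,
\end{equation}
and $F$ obeys the same bound. So $\{g(t)\}$ and $\{F(t)\}$ are uniformly integrable and tight, that is, weakly relatively compact in $L^1$. By the Cauchy--Schwarz inequality the same is true of $\{zg(t)\}$.

Let $\cM$ be the set of all $M[\rho,a,\theta]$, including $0$, and put
\[
\delta(h)=\inf_{M\in\cM}\|h-M\|_{L^1},\qquad
\cK_L=\Big\{h\ge0:\int h\,(1+|z|^2+|\log h|)\,dz\le L\Big\}.
\]
The first lemma concerns a single leaf. Its proof is the argument of Lions~\cite{Lio94}.

\begin{lem}\label{L:leaf}
Let $h_n\in\cK_L$. If $\delta(h_n)\to0$ or $D(h_n)\to0$, then a subsequence converges in $L^1((1+|z|)dz)$ to an element of $\cM$.
\end{lem}

\begin{proof}
Since the second moments are bounded, it suffices to obtain convergence in $L^1$. Passing to a subsequence, $h_n\rightharpoonup h$ weakly in $L^1$. If $h=0$ the convergence is strong, so assume $h\ne0$.

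Suppose that $\|h_n-M_n\|_{L^1}\to0$ with $M_n\in\cM$. Then the $M_n$ are uniformly integrable and tight, and their masses tend to $\int h>0$. Their parameters therefore stay in a compact subset of $(0,\infty)\times\R^N\times(0,\infty)$, and the claim follows.

Suppose that $D(h_n)\to0$. We have
\begin{equation}\label{E:sqrt}
(\alpha-\beta)\log\frac\alpha\beta\ge4\big(\sqrt\alpha-\sqrt\beta\big)^2 ,
\end{equation}
and $B>0$ almost everywhere. So $h_n'h_{n*}'-h_nh_{n*}\to0$ locally in measure. For fixed $\omega$ the collision map is orthogonal on $\R^{2N}$. Hence both products are uniformly integrable and tight, and their difference tends to $0$ in $L^1(\R^{2N}\times S^{N-1})$. Since $h_nh_{n*}\rightharpoonup hh_*$, we get $h'h'_*=hh_*$ almost everywhere. By the classical characterization of equilibria~\cite{CIP94,Lio94}, $h$ is a positive Maxwellian.

Now fix a nonzero kernel $B_0\ge0$ as in Proposition~\ref{P:Lions}. For a constant $c>0$,
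\[
Q_0^+(h_n,h_n)-c\,h_n\,(\Phi_0(|\cdot|)*h_n)\to0\quad\text{in }L^1 .
\]
Replacing $h_n$ by $\min(h_n,K)$ changes $Q_0^+(h_n,h_n)$ by $O(1/\log K)$ in $L^1$, uniformly in $n$. Proposition~\ref{P:Lions} thus shows that $Q_0^+(h_n,h_n)$ is relatively compact in $L^1_{\rm loc}$. The convolutions converge pointwise to a positive function. So a subsequence of $h_n$ converges almost everywhere, and hence in $L^1$.
\end{proof}

For each $t\ge1$, formula~\eqref{E:scaling} allows us to choose times $t_1\in[t,2t]$ and $t_2\in[3t,4t]$ with
\begin{equation}\label{E:good-times}
\int D(g(t_i,y,\cdot))\,dy\le4\int_t^{4t}\cD(s)\,ds\longrightarrow0\qquad(t\to\infty).
\end{equation}
We keep this choice for the rest of the paper.

\begin{lem}\label{L:good}
For $i=1,2$ we have $\int\delta(g(t_i,y,\cdot))\,dy\to0$ as $t\to\infty$, and
\[
\lim_{\sigma\to0}\ \limsup_{t\to\infty}\ \sup_{|\eta|\le\sigma}\iint|g(t_i,y,z+\eta)-g(t_i,y,z)|\,dy\,dz=0 .
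\]
\end{lem}

\begin{proof}
By Lemma~\ref{L:leaf} and contradiction, for all $L,\varepsilon>0$ there is $\sigma>0$ such that $h\in\cK_L$ and $D(h)\le\sigma$ imply
\[
\delta(h)+\sup_{|\eta|\le\sigma}\|h(\cdot+\eta)-h\|_{L^1}\le\varepsilon .
\]
For any $h$ the left side is at most $3\|h\|_{L^1}$. Let $E$ be the set of $y$ for which $g(t_i,y,\cdot)\notin\cK_L$ or $D(g(t_i,y,\cdot))>\sigma$. By~\eqref{E:bounds} and~\eqref{E:good-times}, $|E|\le C/L+o(1)$. The two integrals in the statement are bounded by
\[
\varepsilon|B_R|+3\int_{E\cup\{|y|>R\}}\int g(t_i,y,z)\,dz\,dy .
\]
Take $R$ and $L$ large, using tightness and uniform integrability, and then take $\varepsilon$ small.
\end{proof}

The next lemma is the only place where~\eqref{H} is used directly.

\begin{lem}\label{L:slow}
Assume~\eqref{H}. Then for every $\Lambda>1$,
\[
\sup_{t\le t'\le\Lambda t}\|F(t')-F(t)\|_{L^1}\longrightarrow0\qquad(t\to\infty).
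\]
\end{lem}

\begin{proof}
Put
\[
\nu=\iint B\,g_*\,d\omega\,dz_*,\qquad d=\iint B\,\big(\sqrt{g'g'_*}-\sqrt{gg_*}\big)^2\,d\omega\,dz_* .
\]
From $|\alpha^2-\beta^2|\le(\alpha-\beta)^2+2\beta|\alpha-\beta|$ we get $|Q(g,g)|\le d+2\sqrt{g\nu d}$. Hence
\[
\frac{|Q(g,g)|}{1+g}\le d+\sqrt{\nu d}.
\]
By~\eqref{E:sqrt} and~\eqref{E:scaling}, $s^{\kappa-1}\iint d\,dy\,dz\le\cD(s)$ at time $s$. Since $-N<\gamma<0$, we also have $\iint_{|z|\le R}\nu\,dy\,dz\le C_R$. Proposition~\ref{P:DL}(i) and the Cauchy--Schwarz inequality now give
\begin{align*}
\iint_{|z|\le R}&\big|\log(1+F(t'))-\log(1+F(t))\big|\,dz\,dv\\
&\le\int_t^{\Lambda t}\cD\,ds+\Big(C_R\int_t^{\Lambda t}s^{\kappa-1}ds\Big)^{1/2}\Big(\int_t^{\Lambda t}\cD\,ds\Big)^{1/2}.
\end{align*}
We have $\int_t^{\Lambda t}s^{\kappa-1}ds\le(\Lambda t)^\kappa\log\Lambda$, so the right side tends to $0$ by~\eqref{H}. Finally, for $\alpha,\beta\ge0$,
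\[
|\alpha-\beta|\le(1+K)\,|\log(1+\alpha)-\log(1+\beta)|+(\alpha-K)_++(\beta-K)_+ .
\]
Therefore the upper limit of the quantity in the lemma is at most $C/\log K+C/R^2$, where $K$ and $R$ are arbitrary.
\end{proof}

We come to the key step. Its first half writes one translation as the difference of two others. This is a finite version of the commutator identity behind kinetic hypoellipticity, see~\cite{Bou02}. Fix an even function $0\le\chi\in C_c^\infty(B_1)$ with integral $1$, and let $\chi_r=r^{-N}\chi(\cdot/r)$.

\begin{lem}\label{L:key}
Assume~\eqref{H}. Then for every $A>0$, as $t\to\infty$,
\begin{gather}
\sup_{|\xi|\le A/t}\iint|g(t,y+\xi,z)-g(t,y,z)|\,dy\,dz\to0,\label{E:flat}\\
\iint|g(t,y,z)-F(t,z,y)|\,dy\,dz\to0,\label{E:gF}\\
\int\delta(g(t,y,\cdot))\,dy\to0 .\label{E:allt}
\end{gather}
\end{lem}

\begin{proof}
Let
\[
n_t(\eta,\xi)=\iint|F(t,z+\eta,v+\xi)-F(t,z,v)|\,dz\,dv .
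\]
This function is even and subadditive in $(\eta,\xi)$, and
\begin{equation}\label{E:nt}
|n_{t'}(\eta,\xi)-n_t(\eta,\xi)|\le2\|F(t')-F(t)\|_{L^1}.
\end{equation}
The integral in~\eqref{E:flat} equals $n_t(0,\xi)$. The translation integral in Lemma~\ref{L:good} equals $n_{t_i}(\eta,-\eta/t_i)$. Define
\[
W(A)=\limsup_{t\to\infty}\ \sup_{|\xi|\le A/t}n_t(0,\xi).
\]

Given $|\xi|\le A/t$, put $\eta=(1/t_1-1/t_2)^{-1}\xi$. Since $1/t_1-1/t_2\ge1/(6t)$, we have $|\eta|\le6A$. Moreover,
\[
(0,\xi)=\Big(\eta,-\frac\eta{t_2}\Big)-\Big(\eta,-\frac\eta{t_1}\Big).
\]
By~\eqref{E:nt} and Lemma~\ref{L:slow},
\[
n_t(0,\xi)\le n_{t_1}\Big(\eta,-\frac\eta{t_1}\Big)+n_{t_2}\Big(\eta,-\frac\eta{t_2}\Big)+o(1),
\]
uniformly in $\xi$. Lemma~\ref{L:good} thus gives $W(A)\to0$ as $A\to0$.

On the other hand, we may replace $t$ by $\Lambda t$ in the definition of $W$. Using~\eqref{E:nt} and Lemma~\ref{L:slow} again, we find
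\[
W(A)=\limsup_{t\to\infty}\ \sup_{|\xi|\le A/(\Lambda t)}n_{\Lambda t}(0,\xi)=W(A/\Lambda)\qquad\text{for every }\Lambda>1 .
\]
So $W$ is constant, and therefore zero. This is~\eqref{E:flat}.

Let $\widetilde F$ be the convolution of $F(t)$ with $\chi_{A/t}$ in $v$. Then $\|\widetilde F-F(t)\|_{L^1}\to0$, and
\[
\iint_{|z|\le R}\Big|\widetilde F\Big(z,y-\frac zt\Big)-\widetilde F(z,y)\Big|\,dy\,dz
\le\frac Rt\,\|\nabla_v\widetilde F\|_{L^1}\le\frac{CR}A .
\]
The upper limit of the left side of~\eqref{E:gF} is therefore at most $CR/A+C/R^2$. Letting $A\to\infty$ and then $R\to\infty$ proves~\eqref{E:gF}.

By~\eqref{E:gF} and Lemma~\ref{L:slow}, $\|g(t)-g(t_1)\|_{L^1}\to0$. Since $\delta$ is $1$-Lipschitz on $L^1$, \eqref{E:allt} follows from Lemma~\ref{L:good}.
\end{proof}

The following lemma turns a one-sided balance law into strong convergence.

\begin{lem}\label{L:strong}
Let $\{h(t)\}_{t\ge1}$ be weakly relatively compact in $L^1(\R^N)$, and suppose that $\|h(t)-h(t)*\chi_{A/t}\|_{L^1}\to0$ for every $A>0$. Suppose also that
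\begin{equation}\label{E:balance}
\int\phi\,\big(h(t')-h(t)\big)\,dy\le\frac Ct\|\nabla\phi\|_\infty\qquad(1\le t\le t')
\end{equation}
for all smooth bounded $\phi\ge0$ with bounded gradient. Then $h(t)$ converges strongly in $L^1$.
\end{lem}

\begin{proof}
By~\eqref{E:balance}, $\int\phi h(t)$ has a limit for each such $\phi$. So $h(t)\rightharpoonup h_+$ weakly in $L^1$, and~\eqref{E:balance} holds with $h_+$ in place of $h(t')$. Take $\phi=\chi_{A/t}*\mathbf 1_E$, where $E$ is the set on which $(h_+-h(t))*\chi_{A/t}$ is positive. Then $\|\nabla\phi\|_\infty\le Ct/A$, and so
\[
\big\|\big((h_+-h(t))*\chi_{A/t}\big)_+\big\|_{L^1}\le C/A .
\]
Since $h_+*\chi_{A/t}\to h_+$ in $L^1$, we obtain $\limsup\|(h_+-h(t))_+\|_{L^1}\le C/A$ for every $A$. The negative part also tends to $0$, because $\int(h_+-h(t))\to0$.
\end{proof}

The last lemma is needed only for Theorem~\ref{T:2}.

\begin{lem}\label{L:entropy}
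If $\sup_t\|f(t)\|_{L^p_{x,v}}<\infty$ for some $p>3$, then~\eqref{E:local-entropy} holds.
\end{lem}

\begin{proof}
We may assume $p<\infty$. Let $(t,x)$ range over a bounded set, and write $\langle v\rangle=(1+|v|^2)^{1/2}$. Put
\[
G=f\,\big(1+|\log f|+\log\langle v\rangle\big).
\]
For $r\ge1$ we have
\[
f|\log f|^r\le C_r\big(f^p+f\langle v\rangle^2+e^{-\langle v\rangle^{2/r}/2}\big),
\]
as is seen by treating separately the cases $f\ge1$, $e^{-\langle v\rangle^{2/r}}\le f<1$ and $f<e^{-\langle v\rangle^{2/r}}$. Together with Young's inequality this shows that $G^{p_1}$ and $|v|^kG$ are integrable whenever $3<p_1<p$ and $0<k<2$.

Let $q=2N/(2N+\gamma)\in(1,2)$. We apply the Hardy--Littlewood--Sobolev inequality, and then H\"older's inequality separately on $\{|v|\le R\}$ and $\{|v|>R\}$. Optimizing in $R$ gives
\[
\iint|v-v_*|^\gamma GG_*\,dv\,dv_*\le C\|G\|_{L^q_v}^2
\le C\|G\|_{L^{p_1}_v}^{2\alpha}\,\big\||v|^kG\big\|_{L^1_v}^{2(1-\alpha)},
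\quad \alpha=\frac{k-\gamma/2}{k+N-N/p_1}.
\]
The right side is locally integrable in $(t,x)$ if $2\alpha/p_1+2(1-\alpha)\le1$. For $k=2$ this condition reads $p_1\ge(3+\kappa)/(1+\kappa)$, and it holds strictly. So it also holds for some $k<2$. We conclude that $BGG_*$ is integrable.

Next we show that $Bff_*|\log f'|$ is integrable. The inequality $\beta\log_+\alpha\le\beta\log_+(\beta/c)+c\alpha$, with $c=\langle v'_*\rangle^{-N-1}$, gives
\[
ff_*\log_+f'\le CGG_*+f'\langle v'_*\rangle^{-N-1}.
\]
The right side is integrable against $B$, by the change to post-collisional variables. The same argument applies to $ff_*\log_+f'_*$. For the negative part of $\log f'$ we use
\begin{gather*}
\log_-f'\le|\log(ff_*)|+\Big|\log\frac{f'f'_*}{ff_*}\Big|+\log_+f'_*,\\
ff_*\Big|\log\frac{f'f'_*}{ff_*}\Big|\le(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}+ff_*+f'f'_* ,
\end{gather*}
together with the integrability of $\cD$.

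It follows that $Q^\pm(f,f)(1+|\log f|)$ is integrable. In particular $Q^\pm(f,f)=0$ almost everywhere on $\{f=0\}$. Apply the chain rule along characteristics to $f\log(f+\varepsilon)$ and let $\varepsilon\to0$. Dominated convergence gives
\[
(\partial_t+v\cdot\nabla_x)(f\log f)=(1+\log f)\,Q(f,f).
\]
All the integrals in the usual symmetrization converge absolutely. Hence the integral of the right side in $v$ equals $-D(f)\le0$.
\end{proof}

We can now prove Theorem~\ref{T:1}, Corollary~\ref{C:1} and Theorem~\ref{T:2}.

\begin{proof}[Proof of Theorem~\ref{T:1}]
Let $\rho(t,y)=\int g\,dz$ and $j(t,y)=\int zg\,dz$. Lemma~\ref{L:strong} applies to $\rho$ and to each component of $j$. Indeed, weak compactness was noted after~\eqref{E:bounds}. The condition on the mollifications follows from~\eqref{E:flat} and the bound on $\iint|z|^2g$. The inequality~\eqref{E:balance} is Proposition~\ref{P:DL}(iii). Therefore
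\[
\rho(t)\to\rho_+,\qquad j(t)\to j_+\qquad\text{in }L^1_y .
\]
By the Cauchy--Schwarz inequality $j_+=0$ where $\rho_+=0$, so we can write $j_+=\rho_+a_+$. Now~\eqref{E:moments} follows from~\eqref{E:gF} and the bound on the second moments.

Put
\[
\Delta(t,y)=\inf_{\theta>0}\big\|g(t,y,\cdot)-M[\rho_+(y),a_+(y),\theta]\big\|_{L^1_z}.
\]
We claim that $\Delta(t)\to0$ in $L^1_y$. Since $\Delta\le\rho+\rho_+$, it suffices to prove convergence in measure.

Let $s_n\to\infty$. By~\eqref{E:allt}, after passing to a subsequence we have, for almost every $y$,
\begin{equation}\label{E:ae}
\delta(g(s_n,y,\cdot))\to0,\qquad \rho(s_n,y)\to\rho_+(y),\qquad j(s_n,y)\to j_+(y).
\end{equation}
Fix $L$ and let $Y_n=\{y:g(s_n,y,\cdot)\in\cK_L\}$. Take a point $y$ satisfying~\eqref{E:ae}, and consider only the indices $n$ with $y\in Y_n$. By Lemma~\ref{L:leaf} the corresponding leaves are relatively compact. Each of their limit points belongs to $\cM$ and has mass $\rho_+(y)$ and first moment $j_+(y)$. Hence $\mathbf 1_{Y_n}\Delta(s_n)\to0$ almost everywhere, and so in $L^1_y$. By~\eqref{E:bounds} the complement of $Y_n$ has measure at most $C/L$. As $L$ is arbitrary, the claim follows.

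The infimum in $\Delta$ may be restricted to rational $\theta$. Enumerate the positive rationals, and let $\theta(t,y)$ be the first one which attains the infimum up to $t^{-1}e^{-|y|}$. This function is measurable in $y$, and the claim together with~\eqref{E:gF} gives~\eqref{E:thermal}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:1}]
Scattering means that $F(t)\to f_+$ in $L^1$. The maps $(y,z)\mapsto(y-z/t,z)$ preserve the measure and tend to the identity. So $g(t,y,z)\to f_+(z,y)$ in $L^1$. Lemma~\ref{L:good}, which does not use~\eqref{H}, gives $\delta(f_+(\cdot,y))=0$ for almost every $y$. The set $\cM$ is closed in $L^1$, by the argument in the second paragraph of the proof of Lemma~\ref{L:leaf}. This proves the corollary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:2}]
By Lemma~\ref{L:entropy} it suffices to treat the case where $1<p<\infty$ and~\eqref{E:local-entropy} holds. The case $p=\infty$ then follows by interpolation. With $r=|y|+|z|$ we have
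\[
g\log^2g\le C\big(g^p+r^2g+e^{-r/2}\big),
\]
and so
\begin{equation}\label{E:log2}
\sup_{t\ge1}\iint g\log^2g\,dy\,dz<\infty .
\end{equation}
By the Cauchy--Schwarz inequality, the family $\{g\log g\}$ is uniformly integrable and tight, and
\begin{equation}\label{E:flux}
\sup_{t\ge1}\iint(|y|+|z|)\,g\,|\log g|\,dy\,dz<\infty .
\end{equation}
By Vitali's theorem, the map $g\mapsto g\log g$ is uniformly continuous in the $L^1$ norm on any set where the bounds~\eqref{E:bounds} and~\eqref{E:log2} hold uniformly.

We apply Lemma~\ref{L:strong} to the entropy density
\[
h(t,y)=\int g\log g\,dz .
\]
It is weakly relatively compact, and it is continuous in $t$ with values in $L^1$. The condition on the mollifications follows from~\eqref{E:flat} and the uniform continuity just noted.

To check~\eqref{E:balance}, test~\eqref{E:local-entropy} with $\phi(x/s)$ for $t\le s\le t'$. This is allowed for all times by continuity, and for bounded $\phi$ by a cut-off and~\eqref{E:flux}. We get
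\[
\int\phi\,\big(h(t')-h(t)\big)\,dy\le-\int_t^{t'}\frac1{s^2}\iint z\cdot\nabla\phi(y)\,g\log g\,dy\,dz\,ds\le\frac Ct\|\nabla\phi\|_\infty .
\]
Hence $h(t)\to h_+$ in $L^1_y$.

The entropy of $M[\rho,a,\theta]$ is $\rho\log\rho-\frac N2\rho\log(2\pi e\theta)$. Where $\rho_+>0$ we therefore define $\theta_+$ by
\[
h_+=\rho_+\log\rho_+-\frac N2\,\rho_+\log(2\pi e\theta_+),
\]
and elsewhere we put $\theta_+=1$.

We now repeat the argument in the proof of Theorem~\ref{T:1} with two changes. We add $h(s_n,y)\to h_+(y)$ to~\eqref{E:ae}, and we add the condition $\int g\log^2g\,dz\le L$ to the definition of $Y_n$. By~\eqref{E:log2} the complement of $Y_n$ still has measure at most $C/L$. Under the new condition the entropy of a leaf passes to $L^1$ limits. So every limit point of the leaves at $y$ is an element of $\cM$ with mass $\rho_+(y)$, first moment $j_+(y)$ and entropy $h_+(y)$. There is only one such element, namely $M[\rho_+(y),a_+(y),\theta_+(y)]$. It follows as before that
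\[
\iint\big|g(t,y,z)-M[\rho_+(y),a_+(y),\theta_+(y)](z)\big|\,dy\,dz\longrightarrow0 .
\]

By~\eqref{E:gF}, $F(t)\to f_+$ in $L^1$. Fatou's lemma gives $f_+\in L^p$, and interpolation gives $F(t)\to f_+$ in $L^q$ for $1\le q<p$. Since $U(t)$ is an isometry of $L^q_{x,v}$, the solution scatters to $f_+$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG09} R. Alonso and I. M. Gamba, \emph{Distributional and classical solutions to the Cauchy Boltzmann problem for soft potentials with integrable angular cross section}, J. Stat. Phys. 137 (2009), 1147--1165.

\bibitem{BGGL16} C. Bardos, I. M. Gamba, F. Golse and C. D. Levermore, \emph{Global solutions of the Boltzmann equation over $\R^D$ near global Maxwellians with small mass}, Comm. Math. Phys. 346 (2016), 435--467.

\bibitem{Bou02} F. Bouchut, \emph{Hypoelliptic regularity in kinetic equations}, J. Math. Pures Appl. 81 (2002), 1135--1159.

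\bibitem{CIP94} C. Cercignani, R. Illner and M. Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.

\bibitem{CL26} S. Chaturvedi and J. Luk, \emph{Linear stability of traveling Maxwellians for Landau equation with very soft potentials}, arXiv:2608.18407.

\bibitem{Des90} L. Desvillettes, \emph{Convergence to equilibrium in large time for Boltzmann and B.G.K. equations}, Arch. Rational Mech. Anal. 110 (1990), 73--91.

\bibitem{DV05} L. Desvillettes and C. Villani, \emph{On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation}, Invent. Math. 159 (2005), 245--316.

\bibitem{DL89} R. J. DiPerna and P.-L. Lions, \emph{On the Cauchy problem for Boltzmann equations: global existence and weak stability}, Ann. of Math. 130 (1989), 321--366.

\bibitem{DL91} R. J. DiPerna and P.-L. Lions, \emph{Global solutions of Boltzmann's equation and the entropy inequality}, Arch. Rational Mech. Anal. 114 (1991), 47--55.

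\bibitem{Dol99} J. Dolbeault, \emph{Time-dependent rescalings and dispersion for the Boltzmann equation}, preprint, CEREMADE, 1999.

\bibitem{HJ17} L. He and J.-C. Jiang, \emph{Well-posedness and scattering for the Boltzmann equations: Soft potential with cut-off}, arXiv:1705.01212.

\bibitem{HL23} L.-B. He and W.-W. Li, \emph{Global stability and scattering theory for non-cutoff Boltzmann equation with soft potentials in the whole space: weak collision regime}, arXiv:2309.01496.

\bibitem{IS84} R. Illner and M. Shinbrot, \emph{The Boltzmann equation: global existence for a rare gas in an infinite vacuum}, Comm. Math. Phys. 95 (1984), 217--226.

\bibitem{Li26a} X. Li, \emph{Leafwise thermalization near vacuum for the inhomogeneous Landau equation with very soft and Coulomb potentials}, arXiv:2611.18962.

\bibitem{Li26b} X. Li, \emph{Leafwise thermalization for the cut-off Boltzmann equation and convergence to equilibrium for large homogeneous data}, arXiv:2612.49026.

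\bibitem{Lio94} P.-L. Lions, \emph{Compactness in Boltzmann's equation via Fourier integral operators and applications I, II}, J. Math. Kyoto Univ. 34 (1994), 391--427 and 429--461.

\bibitem{Tos87} G. Toscani, \emph{H-theorem and asymptotic trend of the solution for a rarefied gas in the vacuum}, Arch. Rational Mech. Anal. 100 (1987), 1--12.

\end{thebibliography}

\end{document}
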